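\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pt}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\SAT}{\mathsf{SAT}}
\newcommand{\coNSIZE}{\mathsf{coNSIZE}}
\newcommand{\PV}{\mathsf{PV}}
\newcommand{\APC}{\mathsf{APC}}
\newcommand{\TPV}{\mathsf{T}_{\mathsf{PV}}}
\newcommand{\TAPC}{\mathsf{T}_{\mathsf{APC}}}
\newcommand{\IS}{\mathsf{IS}^1_2}
\newcommand{\LL}{\mathsf{PV}_1+\mathsf{LLIND}(\mathsf{s}\Sigma^b_1)}
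\newcommand{\LB}{\mathsf{LB}}
\newcommand{\ioLB}{\mathsf{ioLB}}
\newcommand{\ex}{\mathsf{exp}}
\newcommand{\Err}{\mathsf{Error}}

\title{On the Unprovability of $\NP\not\subseteq\coNP/\poly$ in $\APC_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditionally that, for some constant $k$, Je\v{r}\'abek's theory $\APC_1$ cannot show that $\SAT$ needs co-nondeterministic circuits of size more than $n^k$ on infinitely many input lengths. This remains so after all true universal sentences are added as axioms. In particular, $\NP\subseteq\coNP/\poly$ is consistent with $\PV_1$ and with $\APC_1$. Unless $\NP\subseteq\Pt/\poly$, every $k>1$ works.

Chen, Li, and Oliveira obtained such a result for the intuitionistic theory $\IS$ and for lower bounds that hold on all large lengths. Earlier unconditional results on these circuits in classical theories concerned average-case lower bounds of sub-exponential size. Our proof turns any constant-round interactive refuter into a forger for a signature scheme, and turns the forger into worst-case circuits for $\SAT$.
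\end{abstract}

\section{Introduction}

\subsection{Context and motivation}

Cook's theory $\PV_1$ \cite{Coo75,KPT91} and Je\v{r}\'abek's theory $\APC_1$ \cite{Jer07} formalize deterministic and probabilistic polynomial-time reasoning. The latter proves the classical lower bounds for bounded-depth and monotone circuits \cite{MP20}. Can these theories separate $\NP$ from $\coNP/\poly$?

Two lines of work give partial negative answers. Pich and Santhanam \cite{PS21} showed that $\PV_1$ cannot prove that a language in $\NP$ is hard \emph{on average} for co-nondeterministic circuits of \emph{sub-exponential} size. Their result covers a fragment of $\APC_1$, and they left the full theory open. It was extended to higher levels of the polynomial hierarchy by Li and Oliveira \cite{LO23}, and to the theory $\LL$ by Je\v{z}il and Tsintsilidas \cite{JT26}, again for average-case sub-exponential bounds.

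Chen, Li, and Oliveira \cite{CLO25} singled out these two restrictions as obstacles. They removed both at the price of passing to \emph{intuitionistic} logic: the theory $\IS$ does not prove worst-case fixed-polynomial lower bounds against co-nondeterministic circuits, once the exponent is large enough.

In both lines of work the unprovable sentence asserts hardness on \emph{every} large input length, whereas $\NP\not\subseteq\coNP/\poly$ only asks for infinitely many. We remove all these restrictions simultaneously.

\subsection{Results}

Let $\TPV$ be the set of true universal sentences in the language of $\PV_1$. Let $\TAPC$ be $\TPV$ together with the dual weak pigeonhole principle for polynomial-time functions. This is a classical theory, and $\PV_1\subseteq\APC_1\subseteq\TAPC$.

\paragraph{Formalizations.}
A \emph{verifier with exponent $c$}, where $c\ge1$ is an integer, is a polynomial-time predicate $M(x,y)$ with $y\in\zo^{|x|^c}$. It defines the language $L(M)=\{x:\exists y\,M(x,y)=1\}$. The usual verifier for formula satisfiability has exponent $1$, and we also call it $\SAT$. A co-nondeterministic circuit $D(x,z)$ accepts $x$ if $D(x,z)=1$ for all $z$. As in \cite{CLO25}, $\Err_M(D,x)$ is the formula
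\[
\exists y,z\,\big(M(x,y)=1\wedge D(x,z)=0\big)\ \vee\ \forall y,z\,\big(M(x,y)=0\wedge D(x,z)=1\big).
\]
The sentence $\ioLB^{\poly}(M,s)$ is
\[
\forall n_0\in\mathsf{Log}\ \ \exists n\in\mathsf{Log},\,n\ge n_0\ \ \forall D\in\coNSIZE[s(n)]\ \ \exists x\in\zo^n\ \ \Err_M(D,x).
\]
It says that the lower bound holds infinitely often. Replacing $\mathsf{Log}$ by $\mathsf{LogLog}$ gives $\ioLB^{\ex}(M,s)$, whose proofs may use objects of length $2^{O(n)}$.

The sentences $\LB^{\poly}(M,s,n_0)$ and $\LB^{\ex}(M,s,n_0)$ of \cite{CLO25} instead fix $n_0\in\bbN$ and assert the lower bound for all $n\ge n_0$. Over $\PV_1$, each implies the corresponding $\ioLB$ sentence.

\begin{thm}\label{thm:main}
Let $M$ be a verifier with exponent $c$.
\begin{enumerate}[label=(\roman*)]
\item \emph{[Exponential Regime]} For every rational $\delta\in(0,1]$, $\ \TAPC\nvdash\ioLB^{\ex}(M,2^{n^\delta})$.
\item \emph{[Polynomial Regime]} There is an integer $k$ such that $\TAPC\nvdash\ioLB^{\poly}(M,n^k)$. Unless $\NP\subseteq\Pt/\poly$, this holds for every rational $k>c$.
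\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} implies the main theorem of \cite{CLO25} (see Section~\ref{sec:general}). For $M=\SAT$ it has the following consequence.

\begin{cor}\label{cor:model}
There are $k\in\bbN$, a model of $\TAPC$, and a length $n_0$ in this model such that, in the model, $\SAT$ has co-nondeterministic circuits of size $n^k$ for all lengths $n\ge n_0$. If $\NP\not\subseteq\coNP/\poly$ is true, then $\ioLB^{\poly}(\SAT,n^k)$ is independent of $\TAPC$ for every rational $k>1$.
\end{cor}

A classical proof of a lower bound gives an \emph{interactive} refuter (Definition~\ref{def:refuter}). This algorithm receives circuits for an interval of input lengths. For a constant number of strings $x$, it asks a teacher for either a witness that $x\in L(M)$ or a certificate that the circuit rejects $x$. If the teacher always answers, the refuter finds a string that has both. Theorem~\ref{thm:main} comes from a lower bound for such algorithms, whose polynomial-time case reads as follows.

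\begin{thm}\label{thm:norefuter}
There is $k$ such that $\SAT$ has no polynomial-time interactive refuter against size $n^k$. Unless $\NP\subseteq\Pt/\poly$, this holds for every rational $k>1$.
\end{thm}

The proof has three steps.
\begin{enumerate}
\item We give the refuter circuits that reject every input, but for which a certificate that $x$ is rejected is a \emph{signature} of $x$. The public key is a table of pairs of satisfiable formulas. The signer knows a satisfying assignment for one random member of each pair.
\item The teacher never decides $L(M)$. It signs whatever it is asked. If the refuter later exhibits a witness for a signed string, the teacher rewinds and supplies that witness instead. Such a witness may leak information about the secret key. We control this by splitting the input lengths into a constant number of levels with separate keys, and eliminating the levels from the top down.
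\item In the end the refuter forges a signature, which reveals an assignment that the signer did not know. This happens for \emph{every} table, so a covering argument gives worst-case circuits for $\SAT$.
\end{enumerate}

A variant of the argument makes the unprovability result of \cite{JT26} worst-case and fixed-polynomial. Here we only handle lower bounds on all large lengths.

\begin{thm}\label{thm:llind}
Let $M$ be a verifier and $n_0\in\bbN$. The theory $\LL$ does not prove $\LB^{\ex}(M,2^{n^\delta},n_0)$ for any rational $\delta\in(0,1]$, and for some integer $k$ it does not prove $\LB^{\poly}(M,n^k,n_0)$.
\end{thm}

Theorem~\ref{thm:main} also lifts to every level of the polynomial hierarchy (Theorem~\ref{thm:ph}). For example, none of $\mathsf{S}^1_2$, $\mathsf{T}^1_2$, and $\APC_2$ proves $\Sigma^p_2\not\subseteq\Pi^p_2/\poly$. We do not settle whether $\mathsf{S}^1_2$ proves $\NP\not\subseteq\coNP/\poly$, and we obtain nothing about the provability of deterministic circuit lower bounds.

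\subsection{Related work}

The results of \cite{PS21,LO23,JT26} build on a technique of Kraj\'{\i}\v{c}ek \cite{Kra11}, developed by Pich \cite{Pic15}, which runs a Student--Teacher game on a Nisan--Wigderson generator and extracts an average-case algorithm. From that technique we keep the use of sets with small pairwise intersections. The result of \cite{LO23} for $\APC_1$ concerns the third level of the hierarchy. It quantifies over the hard function inside the sentence, while we fix the verifier, as \cite{PS21,CLO25} do. From \cite{CLO25} we take the plan of extracting worst-case upper bounds from refuters, the final case analysis, and the recursion on input lengths in Section~\ref{sec:llind}.

The other ingredients also have precedents. Lemma~\ref{lem:cover} is a form of the advice argument of Kraj\'{\i}\v{c}ek, Pudl\'ak, and Takeuti \cite{KPT91}. Our signatures are modeled on Lamport's \cite{Lam79} and on their leakage-resilient versions due to Katz and Vaikuntanathan \cite{KV09}. Knowing a witness for just one of two instances is a device of Feige and Shamir \cite{FS90}. The rewinding is in the spirit of the $\varepsilon$-substitution method (see \cite{Avi02}).

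Kraj\'{\i}\v{c}ek and Pudl\'ak \cite{KP90} showed that $\PV_1$ does not prove super-polynomial lower bounds for extended Frege, in a formalization where the size bound need not be a length. Chen, Rothblum, and Tell \cite{CRT25} obtained an unprovability result in $\APC_1$ for a uniform proof system, under a derandomization assumption. Our theorem is non-uniform and needs no assumption. See \cite{KPS26} for a recent discussion of these barriers.

\section{Preliminaries}

\subsection{Bounded arithmetic}

The language of $\PV_1$ has a function symbol for every polynomial-time algorithm. Strings, tuples, and circuits are coded by numbers, and $|N|$ is the binary length of $N$. A quantifier over $n\in\mathsf{Log}$ abbreviates a quantifier over $N$ with $n=|N|$. For $n\in\mathsf{LogLog}$ one puts $n=||N||$. To treat the two regimes together we write $\lambda(N)$ for $|N|$ or $||N||$, respectively.

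The dual weak pigeonhole principle for a function symbol $f$ is
\begin{equation}\label{eq:dwphp}
\forall p\ \forall A>0\ \forall B\ \ \exists v<A(|B|+1)\ \ \forall u<A|B|\ \ f(p,u)\ne v .
\end{equation}
Adding it for all $f$ to $\PV_1$ gives $\APC_1$, and adding it to $\TPV$ gives $\TAPC$. The scheme $\mathsf{LLIND}(\mathsf{s}\Sigma^b_1)$ is induction up to $||N||$ for formulas $\exists v\le t\,\psi$ with $\psi$ quantifier-free. All theories in this paper are sound, that is, true in $\bbN$.

We use Herbrand's theorem in the following form: if a set of universal sentences has no model, then some finite set of their closed instances has no model.

In $\Err_M$, the string $y$ has length $n^c$ and $z$ assigns values to the nondeterministic inputs of $D$. In \cite{CLO25} both are padded to length $s(n)$. Over $\TPV$ this makes no difference once $s(n)\ge n^c$.

\subsection{Complexity theory}

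Circuits have fan-in two, and size counts gates and inputs. We view $\varphi\in\zo^m$ as a padded Boolean formula, with assignments in $\zo^m$. Fix an integer $\gamma\ge1$ such that, for large $m$, a circuit of size $m^\gamma$ decides, given $\varphi$ and $w$, whether $w$ satisfies $\varphi$. For satisfiable $\varphi$, let $w(\varphi)$ be its lexicographically first satisfying assignment.

Let $Z(m)$ be the least size of a deterministic circuit that outputs a satisfying assignment of every satisfiable $\varphi\in\zo^m$. The Cook--Levin theorem gives the following.

\begin{fact}\label{fact:cl}
For every verifier $M$ there is an integer $e\ge1$ such that, for $n\ge2$, a circuit of size $Z(n^e)+\poly(n)$ decides $L(M)$ on $\zo^n$ and finds a witness when there is one.
\end{fact}

\paragraph{Refuters.}
Fix a verifier $M$ and co-nondeterministic circuits $D_n$, where $D_n$ takes inputs $x$ of length $n$. A \emph{witness} for $x$ is a string $y$ with $M(x,y)=1$. A \emph{certificate} for $x$ is a string $z$ with $D_{|x|}(x,z)=0$. A \emph{conflict} is a triple $(x,y,z)$ where $y$ is a witness and $z$ is a certificate for $x$. Thus $D_{|x|}$ is correct on $x$ exactly when $x$ has a witness or a certificate, but not both.

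\begin{defi}\label{def:refuter}
An \emph{interactive refuter} for $M$ against size $s$, with time scale $\tau$, is a deterministic algorithm for which there are integers $r,C\ge1$ as follows. Its input is a number $n_0\ge2$ and a list $(D_n)_{n_0\le n\le n_0^C}$, where $D_n$ has size at most $s(n)$. Whatever answers it receives, it runs in time polynomial in $\tau(n_0)$ and the input length, and it makes at most $r$ queries in total, of two kinds.
\begin{itemize}
\item A \emph{membership query} is a string $x$ with $n_0\le|x|\le n_0^C$. A legal answer is a witness or a certificate for $x$, with a bit saying which.
\item An \emph{avoidance query} is a tuple $(f,p,A,B)$ with $A>0$ and $f$ from a fixed finite set of function symbols. A legal answer is a number $v$ as in \eqref{eq:dwphp}.
\end{itemize}
If all the answers are legal, the algorithm outputs a conflict. The refuter is \emph{polynomial-time} if $\tau(n)=n$.
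\end{defi}

\section{Unprovability of Lower Bounds in \texorpdfstring{$\APC_1$}{APC1}}\label{sec:main}

We first show that interactive refuters give small circuits for $\SAT$. We then extract such refuters from proofs.

\subsection{Lower bounds for interactive refuters}

Fix $m$ and a finite set $I$ of \emph{cells}. A \emph{table} $\Phi$ assigns a satisfiable formula $\Phi(i,\beta)\in\zo^m$ to each $(i,\beta)\in I\times\zo$. A \emph{key} is a string $b\in\zo^I$. Its \emph{known assignments} are
\[
W(\Phi,b)=\big(w(\Phi(i,b_i))\big)_{i\in I}.
\]
A \emph{fresh assignment} is a pair $(i,w)$ such that $w$ satisfies $\Phi(i,1-b_i)$.

\begin{lem}\label{lem:cover}
Let $F$ be a randomized circuit of size $S$. Suppose that for every table $\Phi$, the output $F(\Phi,b,W(\Phi,b))$ is a fresh assignment with probability at least $\eta>0$, over a uniform key $b$ and the coins of $F$. Then $Z(m)=O\big((S+m^\gamma)\,m|I|/\eta\big)$.
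\end{lem}

\begin{proof}
Let $U\subseteq\zo^m$ be any nonempty set of satisfiable formulas. Draw the entries of $\Phi$ independently and uniformly from $U$. For some cell $i$, with probability at least $\eta/|I|$ the output is a fresh assignment with first component $i$.

By averaging, fix $b$ and the coins, and then all entries except $\Phi(i,1-b_i)$, so that this probability does not decrease. The list $W(\Phi,b)$ does not depend on the remaining entry, so it can be hardwired too. The resulting circuit finds satisfying assignments for at least an $\eta/|I|$ fraction of $U$.

Start with all satisfiable formulas, and apply this repeatedly to the set of those not yet solved. After $\lceil m|I|/\eta\rceil$ steps at most $2^m\exp(-m)<1$ formulas remain. The final circuit runs all the circuits obtained and outputs the first assignment that satisfies its input.
\end{proof}

\paragraph{Signatures.}
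Suppose each string $x$ under consideration comes with an ordered set $S_x\subseteq I$, whose size depends only on $|x|$. A \emph{signature circuit} $D(x,z)$ for $\Phi$ reads $z$ as a list of pairs $(\beta_i,w_i)\in\zo\times\zo^m$, one for each $i\in S_x$. It outputs $0$ if and only if $w_i$ satisfies $\Phi(i,\beta_i)$ for every $i\in S_x$. We call the bits $\beta_i$ the \emph{selectors} of $z$. The circuit does not depend on a key. The \emph{signature} of $x$ under the key $b$ is
\[
\sigma_b(x)=\big(b_i,\,w(\Phi(i,b_i))\big)_{i\in S_x}.
\]
Two properties are immediate.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item $\sigma_b(x)$ is a certificate for $x$. For fixed $\Phi$, it depends on $b$ only through the bits $b_i$ with $i\in S_x$.
\item If a certificate for $x$ has a selector $\beta_i\ne b_i$, then $(i,w_i)$ is a fresh assignment.
\end{enumerate}

The sets $S_x$ will come from a standard random code.

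\begin{lem}\label{lem:code}
Fix an integer $\rho\ge1$ and let $\Sigma=\zo^{4\rho}$. For all $t\ge\nu\ge2$ there is a map $E\colon\zo^\nu\to\Sigma^t$, computed by a circuit of size $O(t(\log t)^{O(1)})$, such that the images of distinct strings agree in fewer than $t/(2\rho)$ positions.
\end{lem}

\begin{proof}
Let $E(u)=Gu$, where $G=(g_{a-a'})_{a,a'}$ is a random $4\rho t\times\nu$ Toeplitz matrix over $\F_2$. Let $u\ne0$, and let $a^*$ be the least index with $u_{a^*}=1$. Then $(Gu)_a$ is the sum of $g_{a-a^*}$ and variables of smaller index, so $Gu$ is uniformly distributed. The probability that at least $t/(2\rho)$ of its $t$ blocks vanish is at most $2^t\cdot2^{-4\rho\cdot t/(2\rho)}=2^{-t}$. There are fewer than $2^t$ nonzero $u$, so some $G$ works for all of them, and the agreement bound follows by linearity.

The vector $Gu$ consists of consecutive coefficients of a product of two polynomials over $\F_2$ of degree $O(t)$. This product reduces to one multiplication of $O(t\log t)$-bit integers, which has circuits of the stated size \cite{SS71}.
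\end{proof}

The next theorem is the main technical result.

\begin{thm}\label{thm:tech}
Let $M$ be a verifier with exponent $c$, and let $d=\gamma+3c+2$. Suppose $M$ has an interactive refuter against size $s$ with time scale $\tau$. Let $\theta>0$ be a constant such that, for all large $m$,
\[
s(n)\ge m^dn^c\qquad\text{whenever } n\ge m^\theta .
\]
Then $Z(m)\le\poly\big(m,\tau(\lceil m^\theta\rceil)\big)$.
\end{thm}

\begin{proof}
Let $r$ and $C$ be the constants of the refuter. Let $m$ be large and put $n_0=\lceil m^\theta\rceil$. We construct a circuit $F$ for Lemma~\ref{lem:cover}.

\medskip\noindent\textbf{Parameters.}
Define the following constants, none of which depends on $m$:
\[
h=\lceil(\theta+1)C\rceil,\qquad r_h=r,\qquad r_{j-1}=r_j2^{r_j}\ \ (1\le j\le h),\qquad \rho=r_0 .
\]
For $0\le j\le h$ put
\[
\nu_j=n_0m^{3j},\qquad \Lambda_j=\nu_j^c,\qquad t_j=m\Lambda_j .
\]
These numbers are at most $\poly(m)$. Since $m(m+1)\le m^3$,
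\begin{equation}\label{eq:short}
(m+1)\,t_{j-1}\le\Lambda_j\qquad(1\le j\le h).
\end{equation}
A string $x$ has \emph{level} $j\in\{1,\dots,h\}$ if $\nu_{j-1}\le|x|<\nu_j$. A conflict $(x,y,z)$ has the level of $x$. As $n_0^C\le m^{(\theta+1)C}<\nu_h$, every membership query has a level.

\medskip\noindent\textbf{The circuits.}
Let $E_j\colon\zo^{\nu_j}\to\Sigma^{t_j}$ be given by Lemma~\ref{lem:code}. Put $I_j=\{j\}\times[t_j]\times\Sigma$ and $I=I_1\cup\dots\cup I_h$. For $x$ of level $j$, let $\hat x=0^{\nu_j-1-|x|}1x$ and
\[
S_x=\{(j,a,E_j(\hat x)_a):a\in[t_j]\}\subseteq I_j .
\]
Distinct strings $x,x'$ of level $j$ have $\hat x\ne\hat x'$, so
\begin{equation}\label{eq:design}
|S_x|=t_j,\qquad |S_x\cap S_{x'}|<t_j/(2\rho).
\end{equation}

Given a table $\Phi$, let $D_n$ be the following signature circuit, where $n_0\le n\le n_0^C$ and strings of length $n$ have level $j$. It computes $E_j(\hat x)$. For each $a\in[t_j]$ it selects one of $2|\Sigma|=O(1)$ hardwired formulas, using $O(m)$ gates, and tests the given assignment. Its size is at most
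\[
t_j\big(m^\gamma+O(m)+(\log t_j)^{O(1)}\big)\ \le\ t_jm^{\gamma+1}\ \le\ m^{\gamma+2}(m^3n)^c\ =\ m^dn^c\ \le\ s(n).
\]
So $(D_n)$ is an admissible input for the refuter. This list is computed from $\Phi$ by a circuit of size $\poly(m)$, and the refuter runs on it in time at most $T=\poly(m,\tau(n_0))$.

A witness for a string of level at most $j$ has at most $\Lambda_j$ bits. By \eqref{eq:short}, so does a certificate for a string of level less than $j$.

\medskip\noindent\textbf{Eliminating one level.}
We define deterministic procedures $P_h,\dots,P_0$ with input $(\Phi,b,W(\Phi,b))$. The procedure $P_j$ makes avoidance queries and membership queries of level at most $j$. It reads $b$ and $W(\Phi,b)$ only on $I_{j+1}\cup\dots\cup I_h$.

The procedure $P_h$ is the refuter, run on $n_0$ and $(D_n)$. The procedure $P_{j-1}$ keeps a partial map $H$, initially empty, from strings of level $j$ to witnesses. It does the following.
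\begin{enumerate}
\item Run $P_j$ from the start. Answer a membership query $x$ of level $j$ with the witness $H(x)$ if this is defined. Otherwise answer with $\sigma_b(x)$, and say that $x$ is \emph{signed in this run}. Forward every other query to the outside and store the answer. If that query was forwarded before, in this or an earlier run, reuse the stored answer.
\item If the output of $P_j$ is not a conflict of level $j$, halt with the same output.
\item If the output is a conflict $(x,y,z)$ of level $j$ and $x$ was signed in this run, set $H(x)=y$ and return to Step~1.
\item If the output is a conflict $(x,y,z)$ of level $j$ and $x$ was not signed in this run, look for a selector $\beta_i\ne b_i$ in $z$. If there is one, output the fresh assignment given by (S2). Otherwise output ``fail''.
\end{enumerate}

\begin{clm}\label{clm:halt}
Whatever answers it receives, $P_{j-1}$ runs $P_j$ at most $2^{r_j}$ times and makes at most $r_{j-1}$ queries.
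\end{clm}

\begin{proof}
By downward induction, $P_j$ halts and makes at most $r_j$ queries. To each run associate the string in $\zo^{r_j}$ whose $a$-th bit is $1$ if and only if the $a$-th query exists and is answered from $H$. Suppose a run ends in Step~3 with the string $x$. The next run is identical until $x$ is first queried, and there the bit changes from $0$ to $1$. So the associated strings increase lexicographically. Hence there are at most $2^{r_j}$ runs and at most $r_j2^{r_j}$ queries.
\end{proof}

\noindent\textbf{Bounding the leakage.}
Fix a table $\Phi$. Also fix a function $\alpha$ that assigns a legal answer to every avoidance query of length at most $T$, and let $\alpha$ answer all such queries for now.

A \emph{$j$-script} is a sequence of $r_j$ entries. Each entry is either the instruction ``sign'', or an explicit answer consisting of a type bit and a string of at most $\Lambda_j$ bits. There are at most $2^{r_j(\Lambda_j+2)}$ such scripts. To run $P_j$ under a script, answer its $a$-th membership query according to the $a$-th entry. The instruction ``sign'' answers a query $x$ of level $j$ with $\sigma_b(x)$, and aborts the run if the query has a lower level.

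Call the key $b$ \emph{$j$-bad} if, under some $j$-script, $P_j$ outputs a conflict $(x,y,z)$ of level $j$ such that $x$ was not signed and all selectors of $z$ agree with $b$.

\begin{clm}\label{clm:bad}
For $1\le j\le h$, a uniform key is $j$-bad with probability at most $1/(2h)$.
\end{clm}

\begin{proof}
Fix $b$ outside $I_j$, and fix a script. The procedure $P_j$ does not read the key or the known assignments on $I_j$. By (S1), we can therefore carry out the run while exposing a bit $b_i$, for $i\in I_j$, only when a string $x'$ with $i\in S_{x'}$ is signed. Conditioned on the whole run, the unexposed bits are uniform and independent.

Suppose the run outputs a conflict $(x,y,z)$ of level $j$ with $x$ not signed. At most $\rho$ strings were signed, so by \eqref{eq:design} at least $t_j/2$ cells of $S_x$ are unexposed. The selectors of $z$ agree with $b$ on these cells with probability at most $2^{-t_j/2}$. A union bound over scripts gives
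\[
\Pr[b\text{ is $j$-bad}]\le2^{\rho(\Lambda_j+2)-m\Lambda_j/2}\le2^{(3\rho-m/2)\Lambda_j}\le\frac1{2h}
\]
for large $m$.
\end{proof}

\begin{clm}\label{clm:correct}
Suppose $b$ is not $j$-bad for any $j$. Then for $0\le j\le h$, whenever its membership queries receive legal answers, $P_j$ outputs a fresh assignment or a conflict of level at most $j$.
\end{clm}

\begin{proof}
For $j=h$ this is the guarantee of the refuter. Assume the claim for $P_j$, and give $P_{j-1}$ any legal answers. These answers may depend on all of $b$.

Every answer that $P_j$ receives is legal: the values of $H$ are witnesses taken from conflicts, and signatures are certificates by (S1). Consider the last run of $P_j$. If it ends in Step~2, the output is a fresh assignment or a conflict of level at most $j-1$, as required.

Suppose it ends in Step~4. Each answer to a membership query in this run is a signature of a string of level $j$, a witness for a string of level at most $j$, or a certificate for a string of level less than $j$. Answers of the last two kinds have at most $\Lambda_j$ bits. Hence the last run is a run under some $j$-script, regardless of what happened in earlier runs. Since $b$ is not $j$-bad, some selector differs from $b$, and $P_{j-1}$ outputs a fresh assignment.
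\end{proof}

There are no membership queries or conflicts of level $0$. By Claims~\ref{clm:bad} and~\ref{clm:correct}, for every $\Phi$ and $\alpha$, the procedure $P_0$ outputs a fresh assignment for at least half of the keys.

\medskip\noindent\textbf{Removing the avoidance queries.}
First answer each new avoidance query of $P_0$ with a uniformly random legal answer. This amounts to choosing $\alpha$ at random, independently of $b$, so $P_0$ succeeds with probability at least $1/2$.

Now let $F$ run $P_0$, but answer each new query $(f,p,A,B)$ with a uniformly random number below the least power of two that is at least $A(|B|+1)$. At least $A$ of these numbers are legal, and $|B|\le T$. So legal answers form at least a $1/(2T+2)$ fraction. There are at most $\rho$ queries. Therefore each execution of the first experiment occurs in $F$ with at least $(2T+2)^{-\rho}$ times its former probability. For every table, $F$ thus outputs a fresh assignment with probability at least
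\[
\eta=\tfrac12(2T+2)^{-\rho}.
\]

By Claim~\ref{clm:halt}, $F$ runs the refuter a constant number of times. With the codes $E_j$ hardwired, it is a randomized circuit of size $\poly(m,T)$. Since $|I|\le\poly(m)$, Lemma~\ref{lem:cover} gives $Z(m)\le\poly(m,T)$.
\end{proof}

\begin{cor}\label{cor:ref}
Let $M$ be a verifier with exponent $c$.
\begin{enumerate}[label=(\roman*)]
\item For $\delta\in(0,1]$, $M$ has no interactive refuter against size $2^{n^\delta}$ with time scale $2^n$.
\item If $k>c$ and $M$ has a polynomial-time interactive refuter against size $n^k$, then $\NP\subseteq\Pt/\poly$.
\item For some integer $k>c$, $M$ has no polynomial-time interactive refuter against size $n^k$.
\end{enumerate}
\end{cor}

\begin{proof}
If $L(M)$ has circuits of size $s(n)$ for all large $n$, then there is no interactive refuter against size $s$. Indeed, for correct circuits every query has a legal answer and no conflict exists.

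For (i), every $\theta>0$ satisfies the hypothesis of Theorem~\ref{thm:tech}. A refuter would thus give $Z(m)\le2^{O(m^\theta)}$. Take $\theta<\delta/e$, with $e$ as in Fact~\ref{fact:cl}. Then $L(M)$ has circuits of size $2^{n^\delta}$ for all large $n$, a contradiction.

For (ii), take $\theta=d/(k-c)$. If $n\ge m^\theta$ then $n^k\ge m^dn^c$, so $Z(m)\le\poly(m)$.

For (iii), if $\NP\not\subseteq\Pt/\poly$ then $k=c+1$ works by (ii). Otherwise take $k>c$ such that $L(M)$ has circuits of size $n^k$ for all large $n$.
\end{proof}

Theorem~\ref{thm:norefuter} is the case $M=\SAT$ of items (ii) and (iii).

\subsection{From proofs to interactive refuters}

\begin{lem}\label{lem:herbrand}
If $\TAPC\vdash\ioLB^{\poly}(M,n^k)$, then $M$ has a polynomial-time interactive refuter against size $n^k$. If $\TAPC\vdash\ioLB^{\ex}(M,2^{n^\delta})$ with $\delta\in(0,1]$, then $M$ has an interactive refuter against size $2^{n^\delta}$ with time scale $2^n$.
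\end{lem}

\begin{proof}
Let $s$ be the size bound. Add a constant $\mathbf N_0$ and function symbols $\mathbf D(N)$, $\mathbf{Ans}(N,x)$, and $\mathbf V_f(p,A,B)$, the last for every symbol $f$ of the original language. Consider the universal closures of the following quantifier-free statements.
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item If $\lambda(N)\ge\lambda(\mathbf N_0)$, then $\mathbf D(N)$ is a co-nondeterministic circuit on inputs of length $\lambda(N)$, of size at most $s(\lambda(N))$.
\item If $\lambda(N)\ge\lambda(\mathbf N_0)$ and $x\in\zo^{\lambda(N)}$, then $\mathbf{Ans}(N,x)$ is a legal answer to $x$ with respect to $\mathbf D(N)$.
\item If $\lambda(N)\ge\lambda(\mathbf N_0)$ and $x\in\zo^{\lambda(N)}$, then $(x,y,z)$ is not a conflict with respect to $\mathbf D(N)$.
\item If $A>0$, then $\mathbf V_f(p,A,B)<A(|B|+1)$, and $u<A|B|$ implies $f(p,u)\ne\mathbf V_f(p,A,B)$.
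\end{enumerate}
Statements (A1)--(A3) imply the negation of the lower bound sentence, and (A4) implies \eqref{eq:dwphp}. Hence they are inconsistent with $\TPV$. By Herbrand's theorem, there is a finite set $\Gamma$ of closed instances of (A1)--(A4) that is not satisfied by any expansion of $\bbN$ to the new symbols.

On input $n_0$ and $(D_n)$, the refuter evaluates all subterms occurring in $\Gamma$, from the inside out. It interprets $\mathbf N_0$ as the least $N_0$ with $\lambda(N_0)=n_0$, and $\mathbf D(N)$ as $D_{\lambda(N)}$. It obtains $\mathbf{Ans}(N,x)$ by the membership query $x$, and $\mathbf V_f(p,A,B)$ by an avoidance query. When the premise of the relevant axiom fails, it uses the value $0$ and makes no query. When a symbol is applied again to the same arguments, it reuses the earlier value. The number of queries is bounded by the number of subterms, which is a constant.

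Suppose the answers are legal. In both regimes $s(\lambda(N))\le\poly(|N|)$, so each symbol increases lengths at most polynomially. All values therefore have length $|N_0|^{O(1)}$. This is $n_0^{O(1)}$ in the polynomial regime and $2^{O(n_0)}$ in the exponential regime. In both cases every value $N$ has $\lambda(N)\le n_0^C$ for a suitable constant $C$, and the running time is as required. For illegal answers, we enforce these bounds by halting when one would be exceeded.

With legal answers, the computed values extend to an expansion of $\bbN$ in which all instances of (A1), (A2), and (A4) in $\Gamma$ are true. So some instance of (A3) in $\Gamma$ is false. The refuter finds it and outputs the corresponding conflict.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:herbrand} with Corollary~\ref{cor:ref}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:model}]
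The first assertion follows from Theorem~\ref{thm:main}(ii) and the completeness theorem. Suppose $\NP\not\subseteq\coNP/\poly$ and $k>1$. Then $\NP\not\subseteq\Pt/\poly$, so $\ioLB^{\poly}(\SAT,n^k)$ is unprovable. The sentence is true, so by soundness its negation is unprovable too.
\end{proof}

\section{Unprovability of Lower Bounds with Double Length Induction}\label{sec:llind}

Proofs in $\LL$ give refuters with an unbounded number of rounds, for which our rewinding is too expensive in the polynomial regime. When only one input length is involved, we can instead let the teacher decide $L(M)$ recursively. We use the following witnessing theorem.

\begin{thm}[Je\v{z}il and Tsintsilidas \cite{JT26}]\label{thm:jt}
Suppose $\LL$ proves $\forall u\,\exists v\le t(u)\,\forall w\le t'(u)\,\psi(u,v,w)$, with $\psi$ quantifier-free. Then a polynomial-time student wins the following game on input $u$ within $(\log|u|)^{O(1)}$ rounds, against every teacher. In each round the student proposes $v\le t(u)$. If $\forall w\le t'(u)\,\psi(u,v,w)$ holds, the student wins. Otherwise the teacher returns a counterexample $w$.
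\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:llind}]
Suppose the theory proves $\LB^{\ex}(M,2^{n^\delta},n_0)$ or $\LB^{\poly}(M,n^{k_0},n_0)$, where $k_0$ is chosen below. Let $\tau(n)=2^n$ or $\tau(n)=n$, respectively. Apply Theorem~\ref{thm:jt} with $u=(N,D)$ and $v=(x,y,z)$, where $w$ consists of the universally quantified strings in $\Err_M$.

A proposal that is not a conflict is refuted by any witness or certificate for its string $x$. (A malformed proposal is refuted by any $w$.) So for large $n$ and any $D$ within the size bound, a student that always receives such answers outputs a conflict. It does so in time $\poly(\tau(n))$ and within $n^g$ rounds, where $g$ is a constant. In the polynomial regime we can take $g=1$.

Let $e$ be as in Fact~\ref{fact:cl}. Put $\theta=1/(2e)$ in the polynomial regime and $\theta=\delta/(2e)$ in the exponential regime. For large $m$ let $n=\lfloor m^\theta\rfloor$, and choose a prime $q$ with $n^{g+1}<q\le2n^{g+1}$. Put $I=\F_q\times\F_q$, and for $x\in\zo^n$ let
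\[
S_x=\{(a,\ x_1+x_2a+\dots+x_na^{n-1}):a\in\F_q\}.
\]
Distinct sets share fewer than $n$ cells, so no $S_x$ is covered by $n^g$ others. For any table there is a signature circuit $D$ of size $\poly(q,m)$. In the polynomial regime this is at most $n^{k_0}$ for a constant $k_0$ depending only on $M$, which defines $k_0$. In the exponential regime it is at most $2^{n^\delta}$.

Run the student on $D$. For each proposed $x$, use the circuit of Fact~\ref{fact:cl} to return a witness if $x\in L(M)$, and return $\sigma_b(x)$ otherwise. The student outputs a conflict $(x,y,z)$. As $x\in L(M)$, it was never signed. Hence some cell of $S_x$ lies in no $S_{x'}$ with $x'$ signed. Let $i$ be the first such cell. By (S1), the bit $b_i$ is uniform conditioned on the run. By (S2), we obtain a fresh assignment with probability at least $1/2$.

The whole computation has size at most $n^gZ(n^e)+\poly(m,\tau(n))$. Lemma~\ref{lem:cover} gives
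\[
Z(m)\le\poly(m,\tau(n))\cdot Z(n^e).
\]

In the polynomial regime, there are constants $K$ and $m_0\ge2$ such that every $m\ge m_0$ satisfies $Z(m)\le m^KZ(m')$ for some $m'\le\sqrt m$. By induction, $Z(m)\le K'm^{2K}$ with $K'=\max_{m<m_0}Z(m)$. So $L(M)$ has polynomial-size circuits, and $\LB^{\poly}(M,n^k,n_0)$ is false for large $k$. Thus either $k_0$ or such a $k$ gives an unprovable sentence.

In the exponential regime, the construction works equally well with any smaller constant $\theta>0$. Take $\theta=\delta/(2e^2)$. Exhaustive search gives $Z(n^e)\le2^{O(n^e)}$, so $Z(m)\le2^{O(m^{\delta/(2e)})}$. By Fact~\ref{fact:cl}, $L(M)$ has circuits of size $2^{O(n^{\delta/2})}$. The provable sentence is then false, contradicting soundness.
\end{proof}

\section{Interpretation and Generalization of the Results}\label{sec:general}

\paragraph{Recovering the intuitionistic result.}
If $\IS\vdash\forall u\,\exists v\,\psi(u,v)$ for an arbitrary formula $\psi$, then $\bbN\models\forall u\,\psi(u,f(u))$ for some polynomial-time $f$ \cite{Bus86,CU93}. Suppose $\IS$ proves one of the $\LB$ sentences. Its hypothesis on $N$ and $D$ is a polynomial-time condition, for which $\IS$ proves the law of excluded middle. So the existential quantifiers over $x,y,z$ can be moved to the front and witnessed by a polynomial-time function. Substituting this function gives a true universal sentence that implies the lower bound. Hence $\TPV$ proves the $\LB$ sentence, and with it the $\ioLB$ sentence. Thus Theorem~\ref{thm:main} implies \cite[Theorem 1.1]{CLO25}.

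\paragraph{The exponent.}
The unconditional $k$ in Theorem~\ref{thm:main}(ii) is not explicit, and there is an obstacle to making it so. Suppose $\Pt=\NP$ and $\LB^{\poly}(\SAT,n^k,n_0)$ is true. Then suitable $x,y,z$ can be found in polynomial time, and as above $\TPV$ proves the sentence. So unprovability for a specified $k$ would show that $\Pt=\NP$ implies $\SAT\in\mathsf{i.o.}\text{-}\coNSIZE[n^k]$. We do not know such an implication for any specified $k$.

\paragraph{Higher levels of the polynomial hierarchy.}
For $\ell\ge1$, take a language with symbols for all polynomial-time algorithms with a $\Sigma^p_{\ell-1}$ oracle. Let $\TAPC^\ell$ consist of its true universal sentences and \eqref{eq:dwphp} for all its symbols. For $\ell\ge2$ this theory contains $\mathsf T^{\ell-1}_2$ \cite{KPT91}. In particular, $\TAPC^2$ contains $\mathsf S^1_2$, $\mathsf T^1_2$, and the theory $\APC_2$ of \cite{BKT14}.

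A \emph{$\Sigma_\ell$-verifier} is defined like a verifier, but with $M(x,y)$ a $\Pi^p_{\ell-1}$ predicate. A \emph{$\Pi_\ell$-circuit} is a circuit preceded by $\ell$ alternating quantifier blocks, the first being $\forall z$. Write $D(x,z)$ for the truth value of the part after $\forall z$. Both $M(x,y)$ and $D(x,z)$ are given by function symbols, and we define $\ioLB_\ell$ by the same formulas as before.

\begin{thm}\label{thm:ph}
Let $\ell\ge1$, and let $M$ be a $\Sigma_\ell$-verifier with exponent $c$. Then $\TAPC^\ell\nvdash\ioLB_\ell^{\ex}(M,2^{n^\delta})$ for every rational $\delta\in(0,1]$, and $\TAPC^\ell\nvdash\ioLB_\ell^{\poly}(M,n^k)$ for some integer $k$. Unless $\Sigma^p_\ell\subseteq\Delta^p_\ell/\poly$, every rational $k>c$ works.
\end{thm}

\begin{proof}
Repeat Section~\ref{sec:main} with the following changes. Replace satisfiable formulas by true quantified Boolean formulas with $\ell$ blocks, the first existential. Say that $w$ satisfies such a formula if substituting $w$ for the first block leaves it true. Give all algorithms and deterministic circuits an oracle for a $\Sigma^p_{\ell-1}$-complete set, and count wires in the size of oracle circuits.

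Satisfaction and conflicts can then be tested in polynomial time. Fact~\ref{fact:cl}, Lemmas~\ref{lem:cover} and~\ref{lem:herbrand}, and Claims~\ref{clm:halt}--\ref{clm:correct} hold with the same proofs. The circuit model matters in two further places.

First, $D_n$ must be a $\Pi_\ell$-circuit. For a suitable $\gamma$, satisfaction is decided by a $\Pi_{\ell-1}$-circuit of size $m^\gamma$. The conjunction of $t_j$ such circuits with disjoint quantified variables is again a $\Pi_{\ell-1}$-circuit, by merging corresponding blocks. Negating it and prefixing $\forall z$ gives a $\Pi_\ell$-circuit within the earlier size bound.

Second, Corollary~\ref{cor:ref} feeds the extracted circuits back to the refuter. Evaluation of oracle circuits is in $\Delta^p_\ell\subseteq\Pi^p_\ell$, so an oracle circuit of size $S$ has an equivalent $\Pi_\ell$-circuit of size $\poly(S)$. This overhead does not affect the proof of that corollary.
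\end{proof}

\paragraph{Limits of the method.}
At the level of $\NP$, a proof in $\mathsf S^1_2$ may give a student whose number of rounds exceeds the size of $D$. Such a student can collect an assignment for every cell in use, and our signatures offer no protection against it. Whether $\NP\subseteq\coNP/\poly$ is consistent with $\mathsf S^1_2$ remains open.

\end{document}
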